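\documentclass[11pt]{amsart}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\RR}{\mathbb R}
\numberwithin{equation}{section}

\title[Uniqueness without convexity]
{On the uniqueness of positive solutions of a weighted $p$-Laplace equation without convexity, the whole subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35J70, 35J60, 35A02}
\keywords{positive solutions, uniqueness, superlinear, critical dimension, separation.}

\begin{document}

\maketitle

\begin{abstract}
We study positive radial solutions of
$$-\Delta_pu=K(|x|)f(u),\quad p>1,$$
in a ball or an annulus of $\RR^n$, with zero boundary values. We prove that there is at most one when $f$ is positive, superlinear and at most critical. Neither convexity nor monotonicity of $uf'(u)/f(u)$ is assumed. For $K\equiv1$ the hypotheses are that $n\ge p^2$, that $f(u)/u^{p-1}$ is strictly increasing, and that $f(u)/u^{p^*-1}$ is nonincreasing, where $p^*=np/(n-p)$. The restriction on the dimension is optimal. For $p=2$ this settles, in dimensions four and five, the question of Brezis and Nirenberg on uniqueness for a sum of two powers.
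\end{abstract}

\section{Introduction and main results}

Uniqueness theorems for positive radial solutions of $\Delta_pu+f(u)=0$ have a long history, see \cite{coff}, \cite{Kw}, \cite{pel-ser}, \cite{pu-ser}, \cite{st} and, for sign changing solutions, \cite{tang}. In the superlinear case they usually require more of $f$ than bounds on its growth. The most common requirement is that $uf'(u)/f(u)$ be nonincreasing. Under this convexity condition, Garc\'{\i}a-Huidobro and Henao \cite{gh} proved uniqueness for the weighted equation $-\Delta_pu=K(|x|)f(u)$, in a ball and in $\RR^n$, for nonlinearities which are nonpositive near $0$.

The convexity condition fails for a sum of two positive powers. Brezis and Nirenberg \cite{bn} raised in 1983 the question of uniqueness for
\begin{equation}\label{bn}
\begin{gathered}
-\Delta u=u^s+\lambda u^q,\quad u>0\quad\mbox{in }B_R(0),\qquad u=0\quad\mbox{on }\partial B_R(0),\\
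\lambda>0,\qquad 1\le q<s\le\frac{n+2}{n-2}.
\end{gathered}
\end{equation}
For $q=1$ uniqueness holds in every dimension $n\ge3$, see \cite{kl}, \cite{sri}, \cite{zhang}, and \cite{ay} for the $p$-Laplacian. For $q>1$ the answer depends on the dimension. Atkinson and Peletier \cite{ap} found two solutions when $n=3$, $s=5$, $1<q<3$ and $\lambda$ is large. Erbe and Tang \cite{et} proved uniqueness for $n\ge6$, and obtained partial results for $n=3,4,5$. Their condition is $(F/f)'\ge(n-2)/(2n)$, where $F(u)=\int_0^uf$, and it fails at the critical value of $s$ when $q<4/(n-2)$. To our knowledge the dimensions four and five have remained open.

If only bounds on the growth of $f$ are allowed, the best result we know is that of Ni and Nussbaum \cite{nn}. It requires $0<f(u)<uf'(u)\le\frac{n}{n-2}f(u)$.

In this paper we show that for $n\ge4$ the constant $n/(n-2)$ can be replaced by the Sobolev exponent $(n+2)/(n-2)$, and that nothing else is needed. We work with the problem
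\begin{equation}\label{eq1}
\begin{gathered}
-\Delta_pu=K(|x|)f(u),\quad x\in\Omega,\quad n>p>1,\\
u>0\quad\mbox{in }\Omega,\qquad u=0\quad\mbox{on }\partial\Omega,
\end{gathered}
\end{equation}
where $\Omega$ is the ball $B_R(0)$ or the annulus $\{R_0<|x|<R\}$. For the ball we put $R_0=0$. The weight $K$ is positive and of class $C^1$ in $(0,\infty)$, and we write
$$p'=\frac p{p-1},\qquad a=\frac{n-p}{p},\qquad \nu=\frac{n-p}{p-1},\qquad b(r)=p+\frac{rK'(r)}{K(r)}.$$
Our assumptions on the weight are
\begin{enumerate}
\item[$(K_1)$] $b$ is positive and nonincreasing in $(R_0,R]$,
\item[$(K_2)$] $b\le\nu$ in $(R_0,R]$.
\end{enumerate}
The first is the condition used in \cite{gh}. For $K\equiv1$ the second means $n\ge p^2$. The critical exponent of the problem is
$$p^*=p+\frac{b(R)}{a}=\frac{p}{n-p}\Bigl(n+\frac{RK'(R)}{K(R)}\Bigr).$$
We assume that $f\in C^1(0,\infty)$ is positive and satisfies
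\begin{enumerate}
\item[$(f_1)$] $f(u)/u^{p-1}$ is strictly increasing in $(0,\infty)$,
\item[$(f_2)$] $uf'(u)\le(p^*-1)f(u)$ for all $u>0$.
\end{enumerate}
By $(f_1)$, $f$ extends continuously to $0$, with $f(0)=0$.

With the notation $\phi_p(s)=|s|^{p-2}s$, radial solutions of \eqref{eq1} solve
\begin{equation}\label{eqB}
\begin{gathered}
-(r^{n-1}\phi_p(u'))'=r^{n-1}K(r)f(u),\quad u>0,\quad 0<r<R,\\
\lim_{r\to0^+}r^{n-1}\phi_p(u'(r))=0,\qquad u(R)=0,
\end{gathered}
\end{equation}
in the case of the ball, and
\begin{equation}\label{eqA}
\begin{gathered}
-(r^{n-1}\phi_p(u'))'=r^{n-1}K(r)f(u),\quad u>0,\quad R_0<r<R,\\
u(R_0)=u(R)=0,
\end{gathered}
\end{equation}
in the case of the annulus. A solution is a function $u\in C[R_0,R]\cap C^1(R_0,R)$ with $r^{n-1}\phi_p(u')\in C^1(R_0,R)$.

Our main results are the following.

\begin{thm}\label{main1}
Let $K$ satisfy $(K_1)$--$(K_2)$ and let $f$ satisfy $(f_1)$--$(f_2)$. Then \eqref{eqB} has at most one solution.
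\end{thm}

\begin{thm}\label{main2}
Let $R_0>0$, let $K$ satisfy $(K_1)$--$(K_2)$ and let $f$ satisfy $(f_1)$--$(f_2)$. Then \eqref{eqA} has at most one solution.
\end{thm}

\begin{coro}\label{cor}
Let $n\ge4$, and let $f\in C^1(0,\infty)$ be positive, with $f(u)/u$ strictly increasing and $f(u)/u^{\frac{n+2}{n-2}}$ nonincreasing. Then $-\Delta u=f(u)$ has at most one positive classical solution in a ball with zero boundary values. In particular, for $n\ge4$, $1<q<s\le\frac{n+2}{n-2}$ and every $\lambda>0$, problem \eqref{bn} has exactly one solution.
\end{coro}

Already for the Laplacian, neither growth condition can be dropped. Uniqueness may fail if one adds a sublinear power \cite{abc} or a supercritical power \cite{nn}. Condition $(K_2)$ is also optimal. The next result extends the example of \cite{ap} to all $p$ and all power weights which violate $(K_2)$.

\begin{thm}\label{main3}
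Let $K(r)=r^\theta$ with $p+\theta>\nu$. Then the interval $(p^*/p',\,p^*-p')$ is nonempty, and for every $q$ in it the function $f(u)=u^{p^*-1}+u^{q-1}$ satisfies $(f_1)$--$(f_2)$. For this $f$, problem \eqref{eqB} has at least two solutions whenever $R$ is large enough.
\end{thm}

Thus, for $K\equiv1$, every superlinear and at most critical $f$ gives uniqueness in every ball if and only if $n\ge p^2$.

As in \cite{coff}, \cite{Kw} and \cite{gh}, we study the derivative $\varphi$ of the solution with respect to the initial value, and we show that it changes sign only once. Several of our tools are known. The Wronskians $M$ and $Q$ of section \ref{basic} are classical, and we take their names from \cite{tang}. For $p=2$ and $K\equiv1$, the Pohozaev function of Lemma \ref{poho} is a multiple of the function $P_2$ of \cite{tang}. The comparison of solutions at equal heights comes from \cite{pel-ser}, and its combination with a Pohozaev identity from \cite{et} and \cite{pu-ser}.

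The new step is the control of $\varphi$ after its first zero. We divide that interval at the point where $-ru'/u$ reaches $\nu$, the decay exponent of the fundamental solution. On each of the two parts we find a monotone linear combination of $\varphi$ and $\varphi'$, see \eqref{Gid} and \eqref{Hid}. Neither identity contains $f'$, and this is why no convexity is needed. The dimension enters only through the sign of one coefficient in \eqref{Hid}.

The paper is organized as follows. Section \ref{prelim} introduces the initial value problem and a Pohozaev inequality. Section \ref{basic} contains the analysis of $\varphi$. In section \ref{sep} we deduce a monotone separation theorem and prove Theorems \ref{main1} and \ref{main2} and Corollary \ref{cor}. In section \ref{examples} we prove Theorem \ref{main3}, give examples, and describe what remains open. The differentiability with respect to the initial value is proved in the appendix.

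\section{Preliminary results}\label{prelim}

In this section we use $(K_1)$, $(f_1)$ and $(f_2)$, but not $(K_2)$. The values of $K$ for $r>R$ play no role in \eqref{eq1}, so we redefine $K(r)=K(R)(r/R)^{b(R)-p}$ for $r\ge R$. Our hypotheses on $b$ then hold in $(R_0,\infty)$. Setting
$$\kappa(s)=\frac{sf'(s)}{f(s)}-(p-1),$$
we obtain from $(f_1)$, $(f_2)$ and $(K_1)$ that
\begin{equation}\label{kappa}
0\le a\,\kappa(s)\le b(r)\qquad\mbox{for all }s>0,\ r>R_0.
\end{equation}
Along a solution, $\kappa$ will stand for $\kappa(u(r))$.

Let $\xi=-r^{n-1}\phi_p(u')$ be the flux. The equation becomes
\begin{equation}\label{sys}
u'=-\phi_{p'}(r^{1-n}\xi),\qquad \xi'=r^{n-1}K(r)f(u).
\end{equation}
For $\alpha>0$ we impose the initial conditions
\begin{equation}\label{ic}
\begin{aligned}
u(0)&=\alpha,&\xi(0)&=0&&\mbox{for the ball},\\
u(R_0)&=0,&\xi(R_0)&=-\alpha&&\mbox{for the annulus}.
\end{aligned}
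\end{equation}
Since $\xi$ is increasing, every solution of \eqref{eqB} or \eqref{eqA} satisfies \eqref{ic} for some $\alpha>0$. The following facts are proved in the appendix.

\begin{lema}\label{diff}
For every $\alpha>0$, problem \eqref{sys}--\eqref{ic} has a unique solution with $u>0$ in a maximal interval $(R_0,\rho(\alpha))$. Moreover:
\begin{enumerate}
\item[(i)] If $\rho(\alpha)<\infty$, then $u(\rho(\alpha))=0$ and $0<\xi(\rho(\alpha))<\infty$. For the ball, $ru'$ and $r^nK$ tend to $0$ as $r\to0$.
\item[(ii)] The functions $u$ and $\xi$ are of class $C^1$ in $(r,\alpha)$ for $R_0<r<\rho(\alpha)$. The derivatives $\varphi=\partial u/\partial\alpha$ and $\psi=\partial\xi/\partial\alpha$ satisfy
\begin{equation}\label{lin}
\varphi'=\frac{u'}{(p-1)\xi}\,\psi,\qquad \psi'=r^{n-1}K(r)f'(u)\varphi
\end{equation}
wherever $\xi\ne0$. They extend continuously to $R_0$, and to $\rho(\alpha)$ if this is finite. At $R_0$ the pair $(\varphi,\psi)$ equals $(1,0)$ for the ball and $(0,-1)$ for the annulus.
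\item[(iii)] The function $\rho$ is lower semicontinuous. The set where it is finite is open, and in this set $\rho$ is of class $C^1$, with $\rho'(\alpha)=-\varphi/u'$ evaluated at $r=\rho(\alpha)$.
\end{enumerate}
\end{lema}

Fix $\alpha$, write $\rho=\rho(\alpha)$, and let
$$J=\{r\in(R_0,\rho)\ :\ \xi(r)>0\}$$
be the interval where $u$ decreases. In $J$ we use the positive Emden--Fowler variables
$$X=-\frac{ru'}{u},\qquad Z=\frac{r\xi'}{(p-1)\xi}=\frac{r^nK(r)f(u)}{(p-1)\xi},$$
and we denote by a dot the operator $r\,d/dr$. From \eqref{sys} we get
\begin{equation}\label{ru}
(ru')'=u'\Bigl(\frac{r\xi'}{(p-1)\xi}-\nu\Bigr)\qquad\mbox{wherever }\xi\neq0.
\end{equation}
Since $pa=(p-1)\nu=n-p$, it follows that in $J$
\begin{equation}\label{XZ}
\begin{gathered}
\dot u=-Xu,\qquad \dot\xi=(p-1)Z\xi,\qquad \dot X=X(X-\nu+Z),\\
\dot Z=Z\bigl[(p-1)(\nu-X-Z)+b-\kappa X\bigr].
\end{gathered}
\end{equation}

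\begin{lema}\label{poho}
In $J$ we have
\begin{equation}\label{P}
P:=aZ-\Bigl(a+\frac{b}{p}\Bigr)(\nu-X)\ge0,
\end{equation}
and $X-\nu+Z>0$. In particular $X$ is strictly increasing.
\end{lema}

\begin{proof}
Fix $r_1\in J$, let $b_1=b(r_1)$, and let $P_1$ be the function obtained from $P$ on replacing $b$ by the constant $b_1$. By \eqref{XZ},
\begin{align*}
\dot P_1-(X-(p-1)Z)P_1
&=Z\Bigl[ab-a\kappa X+\frac{b_1}{p}X-\frac{(p-1)b_1}{p}(\nu-X)\Bigr]\\
&=Z\bigl[a(b-b_1)+X(b_1-a\kappa)\bigr].
\end{align*}
Since $(u\xi)^{\displaystyle\cdot}=-(X-(p-1)Z)u\xi$, this reads
\begin{equation}\label{Pid}
(u\xi P_1)^{\displaystyle\cdot}=u\xi Z\bigl[a(b-b_1)+X(b_1-a\kappa)\bigr].
\end{equation}
The right hand side is nonnegative for $r\le r_1$, by $(K_1)$ and \eqref{kappa}. On the other hand,
\begin{equation}\label{Pexp}
u\xi P_1=\frac{a}{p-1}\,r^nKuf(u)+\Bigl(a+\frac{b_1}{p}\Bigr)\bigl(r|u'|-\nu u\bigr)\xi .
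\end{equation}
At the left endpoint of $J$ both $\xi$ and $ru'$ tend to $0$, so $u\xi P_1$ has a nonnegative limit there. Hence $P(r_1)=P_1(r_1)\ge0$.

The inequality $X-\nu+Z>0$ is obvious if $X\ge\nu$. If $X<\nu$, it follows from \eqref{P}, because $b>0$.
\end{proof}

\section{Basic monotonicity results}\label{basic}

From now on $(K_2)$ is also assumed, and $\alpha>0$ is fixed. We consider the functions
$$M=u\psi-(p-1)\xi\varphi,\qquad Q=r\xi'\varphi-ru'\psi-(n-p)\xi\varphi .$$
Our aim is to prove that $M$ is positive, since
\begin{equation}\label{Mmean}
M=u^p\,\frac{\partial}{\partial\alpha}\Bigl(\frac{\xi}{u^{p-1}}\Bigr),\qquad \frac{\xi}{u^{p-1}}=r^{n-1}\phi_p\Bigl(-\frac{u'}{u}\Bigr).
\end{equation}
Both $M$ and $Q$ are continuous up to $R_0$, and up to $\rho$ if $\rho<\infty$. Using \eqref{lin}, \eqref{ru} and the relation $(r\xi')'=(n-p+b)\xi'+r^nKf'(u)u'$, we find
\begin{equation}\label{MQ}
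M'=\kappa\,\xi'\varphi,\qquad Q'=b\,\xi'\varphi .
\end{equation}
These identities hold wherever $\xi\ne0$, that is, except at one point at most. By Lemma \ref{diff},
\begin{equation}\label{MQ0}
M(R_0)=0,\qquad Q(R_0)\ge0 .
\end{equation}
Indeed, $Q(0)=0$ for the ball, and $Q(R_0)=R_0u'(R_0)>0$ for the annulus.

\subsection{Behavior of $\varphi$ up to its first zero}

The function $\varphi$ is positive to the right of $R_0$. This is clear for the ball. For the annulus it follows from \eqref{lin}, since $u'>0$, $\xi<0$ and $\psi<0$ near $R_0$. Let $(R_0,\tau)$ be the largest subinterval of $(R_0,\rho)$ with left endpoint $R_0$ in which $\varphi>0$.

\begin{lema}\label{first}
The function $M$ is positive in $(R_0,\tau)$. If $\rho<\infty$, then $\tau<\rho$. If $\tau<\rho$, then
$$\tau\in J,\qquad M(\tau)>0,\qquad Q(\tau)>0,\qquad X(\tau)\ge a .$$
\end{lema}

\begin{proof}
By $(f_1)$, and since $u$ is not constant in any interval, $\kappa(u(r))$ is nonnegative and does not vanish identically in any interval. Thus \eqref{MQ} and \eqref{MQ0} show that $M$ is strictly increasing and positive in $(R_0,\tau)$.

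If $\tau=\rho<\infty$, then $M(\rho)=-(p-1)\xi(\rho)\varphi(\rho)\le0$, which is impossible.

Now let $\tau<\rho$. By \eqref{kappa} we have $(Q-aM)'=(b-a\kappa)\xi'\varphi\ge0$ in $(R_0,\tau)$, and so $Q(\tau)\ge aM(\tau)>0$. Since $\varphi(\tau)=0$, we also have $M=u\psi$ and $Q=-ru'\psi$ at $r=\tau$. Therefore
$$-\frac{\tau u'(\tau)}{u(\tau)}=\frac{Q(\tau)}{M(\tau)}\ge a ,$$
and in particular $\tau\in J$.
\end{proof}

\subsection{Behavior of $\varphi$ after its first zero}

In $J$ we set
$$z=\frac{\varphi}{ru'}=-\frac{\varphi}{uX},$$
so that $z>0$ exactly where $\varphi<0$. By \eqref{lin} and \eqref{ru},
$$\dot z=\frac{\psi}{(p-1)\xi}-(Z-\nu)z,$$
and hence
\begin{equation}\label{MQz}
Q=(p-1)u\xi X\,\dot z,\qquad M=(p-1)u\xi\,\bigl[\dot z+(X-\nu+Z)z\bigr].
\end{equation}
From \eqref{MQ} we have $\dot Q=-(p-1)\,b\,u\xi XZz$, and from \eqref{XZ} we have $(u\xi X)^{\displaystyle\cdot}=(pZ-\nu)u\xi X$. Thus $z$ is of class $C^2$ in $J$ and
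\begin{equation}\label{zeq}
\ddot z=(\nu-pZ)\dot z-bZz .
\end{equation}

The two combinations that we need are
$$G=(X-a)\dot z+\frac bp(X-\nu)z,\qquad H=\dot z+(X-\nu)z .$$
The function $b$ is continuous and monotone, but it need not be differentiable. We therefore state the identity for $G$ in terms of Stieltjes measures.

\begin{lema}\label{ident}
In $J$ the following identities hold:
\begin{align}
d(u\xi G)&=u\xi\Bigl[P\dot z\,\frac{dr}{r}+\frac1p(X-\nu)z\,db\Bigr],\label{Gid}\\
(u\xi^{p'}H)^{\displaystyle\cdot}&=u\xi^{p'}Z\bigl[(p+1)(X-\nu)+\nu-b\bigr]z .\label{Hid}
\end{align}
\end{lema}

\begin{proof}
The term with $db$ in \eqref{Gid} comes from the explicit factor $b$ in $G$. To find the other term we differentiate $G$ with this factor held fixed, using \eqref{XZ} and \eqref{zeq}. The coefficient of $z$ in the result is
$$\frac bp\bigl[X(X-\nu+Z)-p(X-a)Z\bigr]=\bigl(X-(p-1)Z\bigr)\frac bp(X-\nu),$$
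where we have used $pa=(p-1)\nu$. The coefficient of $\dot z$ is
$$X(X-\nu+Z)+(X-a)(\nu-pZ)+\frac bp(X-\nu)=\bigl(X-(p-1)Z\bigr)(X-a)+P .$$
The derivative is therefore $(X-(p-1)Z)G+P\dot z$, and multiplication by the integrating factor $u\xi$ gives \eqref{Gid}.

In the same way,
\begin{align*}
\dot H&=(X-pZ)\dot z+\bigl[X(X-\nu+Z)-bZ\bigr]z\\
&=(X-pZ)H+Z\bigl[(p+1)(X-\nu)+\nu-b\bigr]z .
\end{align*}
Since $(u\xi^{p'})^{\displaystyle\cdot}=-(X-pZ)u\xi^{p'}$, we obtain \eqref{Hid}.
\end{proof}

The next proposition is the key to our results.

\begin{prop}\label{key}
The function $M$ is positive in $(R_0,\rho)$, and $\varphi<0$ in $(\tau,\rho)$. If $\rho<\infty$, then $\varphi(\rho)<0$.
\end{prop}

\begin{proof}
By Lemma \ref{first} we may assume that $\tau<\rho$. That lemma and \eqref{MQz} give $[\tau,\rho)\subset J$ and
\begin{equation}\label{start}
z(\tau)=0,\qquad \dot z(\tau)>0,\qquad X(\tau)\ge a .
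\end{equation}
Recall from Lemma \ref{poho} that $X$ is strictly increasing. Let $\sigma$ be the first point of $[\tau,\rho)$ at which $X\ge\nu$, and put $\sigma=\rho$ if there is none. The last case can occur only if $\rho=\infty$, because $X\to\infty$ at a finite zero of $u$.

\medskip
\noindent{\it Step 1: the interval $(\tau,\sigma)$, where $X<\nu$.}
We claim that $\dot z>0$ in this interval. If not, let $r_1\in(\tau,\sigma)$ be the first zero of $\dot z$. In $[\tau,r_1]$ we have
$$z\ge0,\qquad\dot z\ge0,\qquad P\ge0,\qquad X<\nu,\qquad db\le0 .$$
By \eqref{Gid}, $u\xi G$ is nondecreasing there. From \eqref{start} we get $G(\tau)=(X(\tau)-a)\dot z(\tau)\ge0$, and so $G(r_1)\ge0$. But $z(r_1)>0$ and $\dot z(r_1)=0$, whence
$$G(r_1)=\frac{b(r_1)}p\,(X(r_1)-\nu)\,z(r_1)<0 .$$
This contradiction proves the claim.

Consequently $z>0$ in $(\tau,\sigma)$. Since $X-\nu+Z>0$, \eqref{MQz} shows that $M>0$ in $(\tau,\sigma)$. If $\sigma=\rho$ the proof is complete.

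\medskip
\noindent{\it Step 2: the interval $[\sigma,\rho)$, where $X\ge\nu$.}
If $\sigma>\tau$, Step 1 gives $z(\sigma)>0$ and $\dot z(\sigma)\ge0$. If $\sigma=\tau$, we have \eqref{start}. In both cases $H(\sigma)\ge0$, $M(\sigma)>0$, and $z>0$ immediately to the right of $\sigma$.

For $r>\sigma$ we have $X>\nu$, and $(K_2)$ yields
$$(p+1)(X-\nu)+\nu-b>0 .$$
By \eqref{Hid}, $u\xi^{p'}H$ is strictly increasing, and hence positive, for as long as $z$ stays positive. At a first zero of $z$ in $(\sigma,\rho)$ we would have $H=\dot z\le0$, which is a contradiction. Thus $z>0$ and $H>0$ in $(\sigma,\rho)$, and by \eqref{MQz}
\begin{equation}\label{Mlow}
M=(p-1)u\xi\,(H+Zz)>(p-1)\,\xi^{1-p'}\,\bigl(u\xi^{p'}H\bigr)>0 .
\end{equation}

Finally let $\rho<\infty$. The flux $\xi$ is bounded and $u\xi^{p'}H$ is increasing, so \eqref{Mlow} implies $M(\rho)>0$. Since $M(\rho)=-(p-1)\xi(\rho)\varphi(\rho)$, we conclude that $\varphi(\rho)<0$.
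\end{proof}

\section{Monotone separation results and proof of the main theorems}\label{sep}

Proposition \ref{key} gives the following comparison between any two solutions of the initial value problem.

\begin{thm}\label{separation}
Assume $(K_1)$, $(K_2)$, $(f_1)$ and $(f_2)$, let $0<\alpha_1<\alpha_2$, and write $u_i=u(\cdot,\alpha_i)$.
\begin{enumerate}
\item[(i)] If $\rho(\alpha_1)<\infty$, then $\rho'(\alpha_1)<0$ and $\rho(\alpha_2)<\rho(\alpha_1)$.
\item[(ii)] In $(R_0,\rho(\alpha_2))$ we have $u_2'/u_2<u_1'/u_1$. In particular, $u_1$ and $u_2$ intersect at most once in this interval.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{diff}(iii) and Proposition \ref{key}, $\rho'<0$ wherever $\rho$ is finite. Suppose that $\rho(\alpha_1)<\infty$, and let $[\alpha_1,\bar\alpha)$ be the largest interval with left endpoint $\alpha_1$ in which $\rho$ is finite. Then $\rho$ is strictly decreasing in this interval. If $\bar\alpha$ were finite, lower semicontinuity would give $\rho(\bar\alpha)\le\rho(\alpha_1)$. Then $\rho$ would be finite in a neighborhood of $\bar\alpha$, contrary to the choice of $\bar\alpha$. Hence $\bar\alpha=\infty$, and (i) follows.

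By (i), $\rho(\alpha)\ge\rho(\alpha_2)$ for all $\alpha\le\alpha_2$. Fix $r\in(R_0,\rho(\alpha_2))$. By \eqref{Mmean} and Proposition \ref{key}, the function $\alpha\mapsto\phi_p(-u'(r,\alpha)/u(r,\alpha))$ has a positive derivative in $[\alpha_1,\alpha_2]$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Every solution of \eqref{eqB} or \eqref{eqA} is of the form $u(\cdot,\alpha)$ with $\rho(\alpha)=R$. By Theorem \ref{separation}(i), at most one $\alpha$ has this property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The hypotheses give $0<f'(u)\le\frac{n+2}{n-2}f(u)/u$, so $f$ is locally Lipschitz in $[0,\infty)$. By the theorem of Gidas, Ni and Nirenberg \cite{gnn}, every positive solution in a ball is radial. Uniqueness now follows from Theorem \ref{main1} with $p=2$ and $K\equiv1$.

For \eqref{bn} with $q>1$ and $\lambda>0$, a solution exists by \cite{ar} if $s<\frac{n+2}{n-2}$, and by \cite{bn} if $s=\frac{n+2}{n-2}$ and $n\ge4$.
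\end{proof}

\section{Concluding remarks and examples}\label{examples}

We begin with the optimality of $(K_2)$.

\begin{proof}[Proof of Theorem \ref{main3}]
Here $b=p+\theta>\nu$ is constant and $n+\theta=ap^*$. We have $p^*=p+b/a>p+p'=pp'$, and therefore
$$p<\frac{p^*}{p'}<p^*-p'.$$
Thus the interval in the statement is nonempty and $p<q<p^*$, so that $(f_1)$ and $(f_2)$ hold. The results of section \ref{prelim} apply, since they do not use $(K_2)$.

We show that $\rho(\alpha)$ is finite for all $\alpha$ and tends to $\infty$ both as $\alpha\to0$ and as $\alpha\to\infty$. Since $\rho$ is then continuous, it takes every large value at least twice, and the theorem follows. Below, $c$ and $C$ are positive constants independent of $\alpha$.

\medskip
\noindent{\it An upper bound for $u$.}
By \eqref{XZ} and \eqref{P}, $\dot X\ge\frac{b}{n-p}X(\nu-X)$. Hence $r^{-b/(p-1)}X/(\nu-X)$ is nondecreasing while $X<\nu$. Its limit at $r=0$ is
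$$\frac1\nu\Bigl(\frac{f(\alpha)}{(n+\theta)\alpha^{p-1}}\Bigr)^{1/(p-1)}\ge c_0\,\alpha^{\frac{b}{a(p-1)}},\qquad c_0=\frac{1}{\nu(n+\theta)^{1/(p-1)}} .$$
It follows that $X\ge\nu y/(1+y)$ in $(0,\rho)$, where $y=c_0(\alpha^{1/a}r)^{b/(p-1)}$. Integrating, we obtain
\begin{equation}\label{bubble}
u(r)\le\alpha\,U(\alpha^{1/a}r),\qquad U(t)=\bigl(1+c_0t^{b/(p-1)}\bigr)^{-(n-p)/b}.
\end{equation}
The function $U$ decays like $t^{-\nu}$, and the condition $q>p^*/p'$ means that $q\nu>n+\theta$. Consequently
\begin{equation}\label{mass}
\int_0^{\rho}r^{n-1+\theta}u^q\,dr\le C\alpha^{q-p^*}.
\end{equation}

\noindent{\it Finiteness of $\rho$.}
Since $(b-a\kappa)f(u)=a(p^*-q)u^{q-1}$, identity \eqref{Pid} becomes
\begin{equation}\label{Pint}
u\xi P=\frac{a(p^*-q)}{p-1}\int_0^r t^{n+\theta}u^{q-1}|u'|\,dt .
\end{equation}
Suppose that $\rho=\infty$. Then $X<\nu$ everywhere, for otherwise the inequality $\dot X>X(X-\nu)$ would make $X$ blow up at a finite $r$. Hence
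$$u\xi P\le a\,u\xi Z=\frac a{p-1}\,r^{n+\theta}uf(u).$$
By \eqref{bubble} the right hand side tends to $0$ as $r\to\infty$. This contradicts \eqref{Pint}.

\medskip
\noindent{\it The limits of $\rho$.}
From $\xi\le f(\alpha)r^{n+\theta}/(n+\theta)$ we get $\alpha-u\le C(f(\alpha)r^b)^{1/(p-1)}$. Thus $u\ge\alpha/2$ for
$$r\le r_\alpha:=c\,\bigl(\alpha^{p-1}/f(\alpha)\bigr)^{1/b}.$$
In particular $\rho(\alpha)>r_\alpha\to\infty$ as $\alpha\to0$.

For $\alpha\ge1$ we have $r_\alpha\ge c\,\alpha^{-1/a}$, and so
$$\xi(\rho)\ge\xi(r_\alpha)\ge c\,\alpha^{p^*-1}r_\alpha^{\,n+\theta}\ge c\,\alpha^{-1}.$$
By \eqref{Pexp}, the value of $u\xi P$ at $r=\rho$ is $(a+b/p)\rho^{-\nu}\xi(\rho)^{p'}$. Integrating by parts in \eqref{Pint} and using \eqref{mass}, we find
$$\rho(\alpha)^{-\nu}\alpha^{-p'}\le C\alpha^{q-p^*}.$$
Since $q<p^*-p'$, we conclude that $\rho(\alpha)\to\infty$ as $\alpha\to\infty$.
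\end{proof}

Theorem \ref{separation} contains more than uniqueness for the Dirichlet problem. Part (i) shows that the solution is nondegenerate among radial functions, in the sense that $\varphi(R)\ne0$. Part (ii) gives uniqueness of positive radial solutions in a ball under the Robin condition $u'(R)+\beta u(R)=0$, for any $\beta>0$.

As for the nonlinearities, let $\gamma$ be any continuous function on $(0,\infty)$ with values in $(p-1,p^*-1]$. Then
$$f(u)=\exp\int_1^u\frac{\gamma(s)}{s}\,ds$$
satisfies $(f_1)$--$(f_2)$, however much $\gamma$ oscillates. So does every finite sum $\sum c_ju^{q_j}$ with $c_j>0$ and $p-1\le q_j\le p^*-1$, provided that not all the $q_j$ equal $p-1$.

As for the weights, the Matukuma weight $K(r)=1/(1+r^\mu)$ satisfies $(K_1)$--$(K_2)$ when $0<\mu\le p$ and $n\ge p^2$. We have never used that $n$ is an integer. Our theorems therefore also apply to radial solutions of
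$$-\mbox{div}(|x|^k|\nabla u|^{p-2}\nabla u)=|x|^\ell f(u),\qquad 0<p+\ell-k\le\frac{n+k-p}{p-1},$$
with $p^*=p(n+\ell)/(n+k-p)$. For $p=2$, $k=0$ and $-2<\ell\le-1$, this includes the dimension $n=3$.

Two questions are not answered here. The first is to determine exactly for which exponents \eqref{bn} has a unique solution when $n=3$. The second concerns nonlinearities which are negative near $0$, as in \cite{gh}. Step 2 of Proposition \ref{key} uses the positivity of $f$, so our theorems do not cover the ground states of $-\Delta u+u=u^s+\lambda u^q$ in $\RR^n$. For that equation uniqueness can fail when $n=3$ \cite{ddg}. Recent results on its bound states concern a negative coupling \cite{cw} or a small one \cite{gjl}.

\section{Appendix}

{\bf Dependence on the initial value.} We prove Lemma \ref{diff}. The right hand side of \eqref{sys} is of class $C^1$ where $r>0$, $u>0$ and $\xi\ne0$. At such points the standard theory gives uniqueness, $C^1$ dependence on the data, and \eqref{lin}. Three kinds of points remain.

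\medskip
\noindent{\it The origin.} By $(K_1)$ we have $K(r)\le Cr^{b(R)-p}$ for $r\le R$. Let $k(r)=\int_0^rt^{n-1}K(t)dt$. Then $r^nK\to0$ as $r\to0$, and
$$\omega(r):=(r^{1-n}k(r))^{1/(p-1)}\le Cr^{-1+b(R)/(p-1)},$$
so that $\omega$ is integrable near $0$. Problem \eqref{sys}--\eqref{ic} is equivalent to
$$u(r)=\alpha-\int_0^r\omega(t)\,A[u](t)^{1/(p-1)}dt,\qquad A[u](t)=\frac1{k(t)}\int_0^ts^{n-1}K(s)f(u(s))\,ds .$$
Fix $\alpha_0>0$ and consider the functions $u\in C[0,\delta]$ with $|u-\alpha_0|\le\alpha_0/2$. For these, $A[u]$ is an average of $f(u)$ and lies between two positive constants. Hence $u\mapsto A[u]^{1/(p-1)}$ is a $C^1$ map into $L^\infty(0,\delta)$, and its derivative is bounded independently of $\delta$.

For small $\delta$ the right hand side of the integral equation is thus a contraction, uniformly for $\alpha$ near $\alpha_0$. Its fixed point is a $C^1$ function of $\alpha$ with values in $C[0,\delta]$. It follows that $\varphi$ is continuous at $0$ with $\varphi(0)=1$, that $\psi=\int_0^rt^{n-1}Kf'(u)\varphi\,dt\to0$, and that $r|u'|\le Cr\omega(r)\to0$.

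\medskip
\noindent{\it A point where $r>0$, $u>0$ and $\xi=0$.} Here $\xi'>0$, and we take $\xi$ as the independent variable:
$$\frac{dr}{d\xi}=\frac1{r^{n-1}K(r)f(u)},\qquad \frac{du}{d\xi}=-\frac{\phi_{p'}(\xi)\,r^{-(n-1)/(p-1)}}{r^{n-1}K(r)f(u)} .$$
The right hand sides are continuous, and so are their partial derivatives with respect to the unknowns $(r,u)$. The solution is therefore unique, and of class $C^1$ in $\xi$ and the data. Since $dr/d\xi\ne0$, the inverse function theorem shows that $(u,\xi)$ is of class $C^1$ in $(r,\alpha)$.

\medskip
\noindent{\it A point where $r>0$, $u=0$ and $\xi\ne0$.} Here $u'\ne0$, and we take $u\ge0$ as the independent variable:
$$\frac{dr}{du}=-\frac1{\phi_{p'}(r^{1-n}\xi)},\qquad \frac{d\xi}{du}=-\frac{r^{n-1}K(r)f(u)}{\phi_{p'}(r^{1-n}\xi)} .$$
Again the right hand sides and their partial derivatives with respect to the unknowns $(r,\xi)$ are continuous. Thus $r(u,\alpha)$ and $\xi(u,\alpha)$ are of class $C^1$ up to $u=0$. This gives the continuous extension of $\varphi$ and $\psi$, and their values at the inner boundary of an annulus. At a finite $\rho(\alpha)$ it shows that $\rho=r(0,\cdot)$ is finite and of class $C^1$ near $\alpha$, with $\rho'=-\varphi/u'$.

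\medskip
It remains to discuss continuation. Since $\xi$ is increasing, $u$ is bounded in bounded subintervals of $(R_0,\rho)$, and then so is $\xi$. If $\rho<\infty$, then $u$ is monotone near $\rho$. Its limit must be $0$, since otherwise the solution could be continued. In particular $u$ decreases somewhere, and so $\xi(\rho)>0$.

Finally, if $r_1<\rho(\alpha)$, finitely many applications of the local results above show that $r_1<\rho(\tilde\alpha)$ for all $\tilde\alpha$ near $\alpha$. Hence $\rho$ is lower semicontinuous, and the lemma is proved.

\begin{thebibliography}{99}

\bibitem{ay} Adimurthi and S. L. Yadava, An elementary proof of the uniqueness of positive radial solutions of a quasilinear Dirichlet problem, Arch. Rational Mech. Anal. 127 (1994), 219--229.

\bibitem{abc} A. Ambrosetti, H. Brezis and G. Cerami, Combined effects of concave and convex nonlinearities in some elliptic problems, J. Funct. Anal. 122 (1994), 519--543.

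\bibitem{ar} A. Ambrosetti and P. H. Rabinowitz, Dual variational methods in critical point theory and applications, J. Funct. Anal. 14 (1973), 349--381.

\bibitem{ap} F. V. Atkinson and L. A. Peletier, Emden--Fowler equations involving critical exponents, Nonlinear Anal. 10 (1986), 755--776.

\bibitem{bn} H. Brezis and L. Nirenberg, Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents, Comm. Pure Appl. Math. 36 (1983), 437--477.

\bibitem{cw} Z. Cheng and S. Wang, Uniqueness and radial nondegeneracy of nodal states for a mixed-power scalar field equation, arXiv:2610.38347.

\bibitem{coff} C. V. Coffman, Uniqueness of the ground state solution for $\Delta u-u+u^3=0$ and a variational characterization of other solutions, Arch. Rational Mech. Anal. 46 (1972), 81--95.

\bibitem{ddg} J. D\'avila, M. del Pino and I. Guerra, Non-uniqueness of positive ground states of non-linear Schr\"odinger equations, Proc. Lond. Math. Soc. 106 (2013), 318--344.

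\bibitem{et} L. Erbe and M. Tang, Uniqueness theorems for positive radial solutions of quasilinear elliptic equations in a ball, J. Differential Equations 138 (1997), 351--379.

\bibitem{gh} M. Garc\'{\i}a-Huidobro and D. A. Henao, On the uniqueness of positive solutions of a quasilinear equation containing a weighted $p$-Laplacian, the superlinear case, arXiv:math/0608189.

\bibitem{gnn} B. Gidas, W.-M. Ni and L. Nirenberg, Symmetry and related properties via the maximum principle, Comm. Math. Phys. 68 (1979), 209--243.

\bibitem{gjl} Y. Guo, W. Ji and Y. Luo, Uniqueness of bound states for double-power scalar field equations, arXiv:2610.15232.

\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\RR^n$, Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem{kl} M. K. Kwong and Y. Li, Uniqueness of radial solutions of semilinear elliptic equations, Trans. Amer. Math. Soc. 333 (1992), 339--363.

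\bibitem{nn} W.-M. Ni and R. D. Nussbaum, Uniqueness and nonuniqueness for positive radial solutions of $\Delta u+f(u,r)=0$, Comm. Pure Appl. Math. 38 (1985), 67--108.

\bibitem{pel-ser} L. A. Peletier and J. Serrin, Uniqueness of positive solutions of semilinear equations in $\RR^n$, Arch. Rational Mech. Anal. 81 (1983), 181--197.

\bibitem{pu-ser} P. Pucci and J. Serrin, Uniqueness of ground states for quasilinear elliptic operators, Indiana Univ. Math. J. 47 (1998), 501--528.

\bibitem{st} J. Serrin and M. Tang, Uniqueness of ground states for quasilinear elliptic equations, Indiana Univ. Math. J. 49 (2000), 897--923.

\bibitem{sri} P. N. Srikanth, Uniqueness of solutions of nonlinear Dirichlet problems, Differential Integral Equations 6 (1993), 663--670.

\bibitem{tang} M. Tang, Uniqueness of bound states to $\Delta u-u+|u|^{p-1}u=0$ in $\RR^n$, $n\ge3$, arXiv:2409.06915.

\bibitem{zhang} L. Zhang, Uniqueness of positive solutions of $\Delta u+u+u^p=0$ in a ball, Comm. Partial Differential Equations 17 (1992), 1141--1164.

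\end{thebibliography}

\end{document}
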